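\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\frob}[1]{\|#1\|_F}
\newcommand{\infn}[1]{\|#1\|_\infty}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\title{Robust PCA up to the Identifiability Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robust PCA asks us to split an $m\times n$ matrix ($m\le n$) into a $\mu$-incoherent matrix of rank $r$ and a matrix with at most an $\alpha$ fraction of non-zeros in each row and column. Known algorithms succeed when $\alpha\mu^2r$ is below a small constant. We show that the exact threshold is $1/4$. Below it, an explicit semidefinite program recovers both components in polynomial time. At $1/4$ the decomposition need not be unique, and the usual nuclear norm relaxation can fail already at $2/9$. Under dense noise, the error of our program is within a factor $4$ of the worst-case optimum, up to the threshold.

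We also give a sublinear algorithm. For $\alpha\mu^2r$ bounded away from $1/4$, it reads $\wt O(nr+\mu^4r^2)$ entries, which is optimal up to logarithmic factors, and runs in time $\wt O(nr^2+\poly(\mu^2r))$. No bound depends on the condition number.
\end{abstract}

\paragraph{Keywords:} Robust PCA, matrix decomposition, sharp threshold, semidefinite programming, sublinear algorithms.

\section{Introduction}

A few grossly wrong entries can destroy the principal components of a data matrix. Robust PCA models this by writing the data as $M=L^*+S^*$, where $L^*$ has low rank and $S^*$ is sparse, and asks for the two terms. In the deterministic model of \cite{CSPW11}, an adversary chooses the positions and values of the corruptions, subject to a budget of an $\alpha$ fraction of each row and each column. If $L^*$ has rank $r$ and incoherence $\mu$, the relevant parameters are
\[
\nu:=\mu^2r\qquad\text{and}\qquad\rho:=\alpha\mu^2r .
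\]
Netrapalli, Niranjan, Sanghavi, Anandkumar and Jain \cite{NNS14} proved that their alternating projection method AltProj recovers $L^*$ when $\rho\le1/512$, in time $O(r^2mn\log(1/\epsilon))$. They also observed that $\rho$ cannot exceed a constant. Later work has reduced the running time, but to our knowledge the critical value of $\rho$ has not been determined, either for uniqueness or for efficient recovery.

In this paper we show that both critical values equal $1/4$, and that this threshold can be approached while reading almost as few entries as are needed without corruptions.

\subsection{Summary of Contributions}

We give a semidefinite program (SDP) that recovers $L^*$ and $S^*$ whenever $\rho<1/4$ (Theorem~\ref{thm:main}). Its only parameter is $\alpha$. For every $\mu$ and $r$, subject to a divisibility condition on the dimensions, uniqueness fails at $\rho=1/4$ (Theorem~\ref{thm:lower}).

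If $M$ also contains arbitrary dense noise $N^*$, the same program has error at most $4\frob{N^*}/\sqrt{1-4\rho}$ (Theorem~\ref{thm:noise}). No estimator can guarantee less than $\frob{N^*}/\sqrt{1-4\rho}$.

We then show that the SDP need only be solved on a random submatrix of side $\wt O(\nu)$ (Theorem~\ref{thm:fast}). The table compares the guarantees. It suppresses logarithmic factors, and $\delta>0$ is fixed.

\begin{center}
\begin{tabular}{llll}
\hline
Method & Corruption level & Entries read & Time\\
\hline
Convex relaxation \cite{HKZ11} & $\rho<1/8$ & $mn$ & $\poly(n)$\\
AltProj \cite{NNS14} & $\rho\le1/512$ & $mn$ & $r^2mn$\\
PG-RMC \cite{CGJ17}, $n=O(m)$ & $\rho\le$ small constant & $\mu^4r^2n$ & $\mu^4r^3n$\\
\hline
Theorem~\ref{thm:main} & $\rho<1/4$ & $mn$ & $\poly(n)$\\
Theorem~\ref{thm:fast}(a) & $\rho\le(1-\delta)/4$ & $nr+\mu^4r^2$ & $nr^2+\poly(\mu^2r)$\\
Theorem~\ref{thm:fast}(b) & $\rho\le1/100$ & $nr+\mu^4r^2$ & $nr^2+\mu^6r^3$\\
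\hline
\end{tabular}
\end{center}

The polynomial in Theorem~\ref{thm:fast}(a) comes from a general SDP solver and has high degree. It is dominated by $nr^2$ when $\nu$ is at most a small fixed power of $n$. For larger $\nu$, we obtain a cubic additive term only in the range of part (b).

\paragraph{Overview of our techniques:} The constant $1/4$ comes from a short uniqueness argument. Suppose that $L_1+S_1=L_2+S_2$, and let $D=S_1-S_2$. Let $P_1$ project onto the column space of $L_1$ and $Q_2$ onto the row space of $L_2$. Then $(I-P_1)D(I-Q_2)=0$. Each row and column of $D$ has at most a $2\alpha$ fraction of non-zeros, so incoherence gives
\begin{equation}\label{eq:unique}
\frob D^2\le\frob{P_1D}^2+\frob{DQ_2}^2\le2\rho\frob D^2+2\rho\frob D^2 .
\end{equation}
Thus $D=0$ when $\rho<1/4$. We build a convex program in which \eqref{eq:unique} survives without loss. The obstacle is that the program knows neither the true support nor the true subspaces. We split each row and column along the true support, \emph{in the analysis only}. On the support, the required inequality holds automatically, because the support is small. Off the support, it follows from a constraint that does not mention the support.

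\subsection{Related Work}

The first guarantees for robust PCA \cite{CSPW11,CLMW11} concern the program
\begin{equation}\label{eq:pcp}
\min_L\ \|L\|_*+\lambda\|M-L\|_1 .
\end{equation}
Hsu, Kakade and Zhang \cite{HKZ11} obtained the optimal order $\rho=O(1)$ in the deterministic model. Their simplified conditions give $\rho\le1/15$. Optimizing the free constant in their general conditions gives $\rho<1/8$, the largest range we know of. They also prove transversality of a \emph{given} support and tangent space for $\rho<1/3$; this does not exclude a second decomposition with another support. Theorem~\ref{thm:lower}(b) shows that \eqref{eq:pcp} cannot reach $1/4$ with any choice of $\lambda$ that depends only on the model parameters. The fraction $1/4$ also appears in adversarial angular synchronization \cite{ML23}, a rank-one problem with entries of modulus one.

Among non-convex methods, \cite{YPCC16,CCW19,TMC21} have cheap iterations, but require $\alpha$ to be smaller by powers of the rank or the condition number. Cherapanamjeri, Gupta and Jain \cite{CGJ17} keep $\rho$ constant and run in sublinear time. Their entries are sampled uniformly, which also covers robust matrix completion, whereas our algorithm chooses which entries to read.

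Solving robust PCA on sampled rows and columns is not new. See \cite{RA17} and the robust CUR method of \cite{CHHN21}, whose tolerance depends on the condition number. Sampling by estimated leverage scores appears in \cite{CBSW15}, for completion without corruptions. We combine these ideas so that the threshold is preserved and the condition number disappears.

Turning a uniqueness proof into an SDP follows the sum-of-squares approach to robust statistics \cite{HL18,KSS18}, although we need no hierarchy. Our column constraint is in the spirit of the sparse PCA relaxation of \cite{dEJL07}, and \eqref{eq:unique} is an uncertainty principle of the kind introduced in \cite{CSPW11}. Thresholding so as to stay inside the true support, and bounding entries by a Neumann series, are taken from \cite{NNS14}.

\section{Algorithm}\label{sec:alg}

We write $\|\cdot\|_2$ for the spectral norm and $\infn\cdot$ for the largest absolute entry. $\Diag(A)$ is the diagonal part of $A$. The map $HT_\zeta$ keeps the entries of absolute value greater than $\zeta$ and zeroes the rest. We assume $n\ge2$ and count real arithmetic operations, charging $O(d^3)$ for a $d\times d$ SVD.

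\textbf{The semidefinite program:} We relax the problem of minimizing $\frob{(M-S)(I-Q)}^2$ over sparse matrices $S$ and incoherent projections $Q$. The variables are a matrix $S\in\R^{m\times n}$ with columns $s_j$, and symmetric matrices
\[
\Sigma_1,\dots,\Sigma_n\in\R^{m\times m},\qquad W_1,\dots,W_m\in\R^{n\times n},\qquad G\in\R^{(m+n)\times(m+n)}.
\]
Define
\[
Z=\begin{pmatrix}\sum_j\Sigma_j&S\\S^\top&I_n\end{pmatrix},\qquad K_X=\begin{pmatrix}I_m&-X\end{pmatrix}\quad\text{for }X\in\R^{m\times n}.
\]
For a matrix $A$ of order $m+n$, let $A[i]$ be its principal submatrix on the indices $i,m+1,\dots,m+n$. The program is
\begin{align}
\text{minimize}\quad&\tr(K_MGK_M^\top)\tag{SDP}\label{eq:sdp}\\
\text{subject to}\quad&s_js_j^\top\preceq\Sigma_j\preceq\alpha m\Diag(\Sigma_j)&&(j\le n),\tag{C1}\label{c1}\\
&0\preceq G\preceq Z,\tag{C2}\label{c2}\\
&W_i\succeq0,\quad(G-\tfrac12Z)[i]\succeq\begin{pmatrix}0&0\\0&\alpha n\Diag(W_i)-W_i\end{pmatrix}&&(i\le m).\tag{C3}\label{c3}
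\end{align}
The first inequality of \eqref{c1} is a linear matrix inequality by Schur complements. In the intended solution, $\Sigma_j=s_js_j^\top$, and $G$ is the Gram matrix of the rows of $\binom SI(I-Q)$. Constraint \eqref{c1} expresses column sparsity. Constraint \eqref{c3} certifies that $Q$ captures at most half of the energy of the difference between row $i$ of $S$ and any sparse vector.

\begin{algorithm}[h]
\caption{Robust PCA by semidefinite programming}\label{alg:sdp}
\begin{algorithmic}[1]
\STATE \textbf{Input}: $M$, sparsity $\alpha$, margin $\delta$, accuracy $\epsilon$. Set $\zeta=\epsilon/(2\sqrt{mn})$.
\STATE Find a feasible point of \eqref{eq:sdp} with objective value at most $\delta\zeta^2/2$.
\STATE \textbf{Return}: $\wh S=HT_\zeta(S)$ and $\wh L=M-\wh S$.
\end{algorithmic}
\end{algorithm}

When solving \eqref{eq:sdp} we assume $\alpha m\ge2$, which loses nothing. If $\alpha m<1$, then $S^*=0$. If $1\le\alpha m<2$, stack two copies of $M$, which preserves $\alpha,\mu,r$, and average the two halves of the output.

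\textbf{The sublinear algorithm:} Algorithm~\ref{alg:fast} first cleans a small random submatrix, the \emph{core}. The singular vectors of the cleaned core turn each remaining row and column into a regression problem with sparse errors. The routine \textsc{Decode} (Lemma~\ref{lem:decode}) solves these problems by sampling $O(r\log n)$ coordinates according to leverage scores and thresholding iteratively. When $\rho\le1/100$, the core can be cleaned by \textsc{Ridge} (Lemma~\ref{lem:ridge}), which thresholds the residuals of a ridge regression.

\begin{algorithm}[h]
\caption{Sublinear robust PCA}\label{alg:fast}
\begin{algorithmic}[1]
\STATE \textbf{Input}: access to the entries of $M$; parameters $\nu,\delta,\epsilon$.
\STATE Set $d=\lceil c_0\nu\delta^{-2}\log n\rceil$, $\tau=\epsilon/(nd)^{c_1}$ and $\eta=\tau/(100\sqrt d)$.
\STATE Draw lists $\cI$ of $d$ rows and $\cJ$ of $d$ columns, uniformly with replacement.
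\STATE Apply Algorithm~\ref{alg:sdp} or \textsc{Ridge} to $M_{\cI\cJ}$, obtaining $\wh C$ with $\frob{\wh C-L^*_{\cI\cJ}}\le\eta$.
\STATE Let $\wh U\wh\Lambda\wh V^\top$ be the part of the SVD of $\wh C$ with singular values above $\tau$. If it is empty, return $0$.
\STATE $\wh X=\textsc{Decode}(M_{:\cJ},\wh V,2\sqrt n\,\tau)$ and $\wh Y=\textsc{Decode}((M_{\cI:})^\top,\wh U,2\sqrt n\,\tau)$.
\STATE \textbf{Return}: $\wh L=\wh X\wh\Lambda^{-1}\wh Y^\top$, in factored form.
\end{algorithmic}
\end{algorithm}

\textbf{Parameters:} The numbers $c_0,c_1$ are sufficiently large absolute constants. The sparsity level and margin used in line 4 are given in Appendix~\ref{app:fast}. Neither algorithm needs the rank.

\section{Analysis}\label{sec:analysis}

We use the model of \cite{NNS14}, with $\mu\ge1$. Let $P$ and $Q$ be the orthogonal projections onto the column space and the row space of $L^*$.
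\begin{enumerate}
\item[(L1)] $\operatorname{rank}(L^*)\le r$.
\item[(L2)] $P_{ii}\le\mu^2r/m$ for all $i$, and $Q_{jj}\le\mu^2r/n$ for all $j$.
\item[(S1)] $S^*$ has at most $\alpha n$ non-zeros in each row and at most $\alpha m$ in each column.
\end{enumerate}

\begin{theorem}[Noiseless Recovery]\label{thm:main}
Let $M=L^*+S^*$ satisfy (L1), (L2) and (S1), with $\rho=\alpha\mu^2r<1/4$. Then \eqref{eq:sdp} has optimal value $0$, and every minimizer has $S=S^*$. For $0<\delta\le1-4\rho$, Algorithm~\ref{alg:sdp} takes $\poly(n)\log(2+\frob M/(\delta\epsilon))$ operations, and
\[
\frob{\wh L-L^*}\le\epsilon,\qquad\infn{\wh S-S^*}\le\frac\epsilon{\sqrt{mn}},\qquad\Supp(\wh S)\subseteq\Supp(S^*).
\]
\end{theorem}

These are the conclusions of \cite[Theorem~1]{NNS14}, with $\rho<1/4$ in place of $\rho\le1/512$. They follow from a stability result.

\begin{theorem}[Noisy Recovery]\label{thm:noise}
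Let $M=L^*+S^*+N^*$, where (L1), (L2) and (S1) hold with $\rho<1/4$, and $N^*$ is arbitrary. Then \eqref{eq:sdp} has a feasible point of value at most $\frob{N^*}^2$. For $\eta\ge0$, every feasible point of value at most $\frob{N^*}^2+\eta^2$ satisfies
\[
\frob{S-S^*}\le\frac{\sqrt2\,(2\frob{N^*}+\eta)}{\sqrt{1-4\rho}},\qquad\frob{(M-S)-L^*}\le\frac{4\frob{N^*}+2\eta}{\sqrt{1-4\rho}} .
\]
\end{theorem}

\textbf{Remark (noise level):} Such a point can be found in polynomial time (Lemma~\ref{lem:solve}). The Frobenius bound in \cite[Theorem~2]{NNS14} is at least $16\mu^2\sqrt r\,\frob{N^*}$, and assumes $\infn{N^*}\le\sigma_r(L^*)/(100n)$. We remove the factor $\mu^2\sqrt r$ and the assumption. We do not claim entrywise or support guarantees under noise.

\begin{theorem}[Sublinear Recovery]\label{thm:fast}
Let $M=L^*+S^*$ satisfy (L1), (L2) and (S1), with $\rho\le(1-\delta)/4$ and $0<\delta\le1/2$. Put $d=\lceil c_0\nu\delta^{-2}\log n\rceil$ and $\vartheta=\log(nd(2+\infn M/\epsilon))$. With probability at least $1-1/n$, Algorithm~\ref{alg:fast} reads $O(nr\log n+d^2)$ entries and returns $\wh L$ of rank at most $r$ with $\frob{\wh L-L^*}\le\epsilon$. The number of operations is
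\begin{enumerate}
\item[(a)] $O\big((nr^2\log n+d^{O(1)})\,\vartheta\big)$, if line 4 uses Algorithm~\ref{alg:sdp};
\item[(b)] $O\big((nr^2\log n+d^3)\,\vartheta\big)$, if $\rho\le1/100$, $\delta=1/2$ and line 4 uses \textsc{Ridge}.
\end{enumerate}
\end{theorem}

\textbf{Remark (running time):} For bounded $\mu$, part (b) takes time $\wt O(nr^2)$ at every rank. Up to logarithms, this is the cost of evaluating a rank-$r$ factorization on $nr$ entries in the usual way.

\begin{theorem}[Lower Bounds]\label{thm:lower}\leavevmode
\begin{enumerate}
\item[(a)] Let $h\ge2g\ge2$ be integers, let $\rho=g/(2h)$, and suppose that $m/\nu$ and $n/\nu$ are multiples of $2h$. Some matrix has two decompositions $L_1+S_1+N_1=L_2+S_2+N_2$ that satisfy (L1), (L2) and (S1), with $L_1\ne L_2$ and
\[
\frob{N_1}=\frob{N_2}=\tfrac12\sqrt{1-4\rho}\,\frob{L_1-L_2}.
\]
In particular, taking $g=1$ and $h=2$, the noiseless decomposition is not unique at $\rho=1/4$.
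\item[(b)] Let $m=n$ be a multiple of $9$, $\mu=r=1$ and $\alpha=2/9$. For every $\lambda>0$ there is a noiseless instance on which $L^*$ does not minimize \eqref{eq:pcp}.
\item[(c)] Suppose that a randomized adaptive algorithm recovers every $L^*$ satisfying (L1) and (L2) to Frobenius error $\epsilon$ with probability at least $2/3$, when $M=L^*$. In the worst case it reads at least $nr$ entries if $\mu\ge2$ and $r\le m$, and at least $\nu^2/6$ entries if $\nu$ is an integer dividing $m$ and $n$.
\end{enumerate}
\end{theorem}

\textbf{Remark (optimality):} In (a), any estimate is at distance at least $\frob{N_1}/\sqrt{1-4\rho}$ from $L_1$ or from $L_2$. So Theorem~\ref{thm:noise} is optimal within a factor $4$. By (c), for fixed $\delta$, both terms in the number of entries read by Algorithm~\ref{alg:fast} are needed, up to logarithmic factors.

\subsection{Proof Sketch}

We outline the proof of Theorem~\ref{thm:noise}, which implies Theorem~\ref{thm:main}. The appendices contain all the details. For a feasible point, put
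\begin{equation}\label{eq:DF}
\Delta=K_{S^*}ZK_{S^*}^\top,\qquad F=K_{S^*}GK_{S^*}^\top .
\end{equation}
These stand for $DD^\top$ and $D(I-Q_2)D^\top$ in \eqref{eq:unique}. By \eqref{c2}, $0\preceq F\preceq\Delta$.

\textbf{Step I: The truth is feasible.} The certificate $W_i$ is twice the restriction of $Q$ to the uncorrupted coordinates of row $i$.

\textbf{Step II: Little of the error lies in the true column space.} Constraint \eqref{c1} gives $\Delta\preceq2\alpha m\Diag(\Delta)$, and hence $\tr(PF)\le2\rho\tr\Delta$.

\textbf{Step III: Half of the error is visible in $F$.} Testing \eqref{c3} on the rows of $S^*$ gives $\tr F\ge\frac12\tr\Delta$.

\textbf{Step IV: The objective controls the rest.} Steps II and III give $\tr((I-P)F)\ge(\frac12-2\rho)\tr\Delta$. Since $(I-P)L^*=0$, the left side is bounded in terms of the objective and the noise. Finally, $\tr\Delta\ge\frob{S-S^*}^2$.

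\section{Conclusion}

In the deterministic model, robust PCA has no computational gap: polynomial-time recovery is possible exactly up to the uniqueness threshold $\alpha\mu^2r=1/4$. Our results are theoretical, and \eqref{eq:sdp} is too large to be practical. We have not shown that the additive cost in Theorem~\ref{thm:fast}(a) can be made cubic in $\mu^2r$, which would give time $\wt O(nr^2)$ for bounded $\mu$ and all ranks near the threshold. We also leave open whether the threshold can be reached from $\wt O(\mu^2rn)$ uniformly sampled entries.

\appendix

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:noise}}

We begin with two elementary lemmas. For a square matrix $A$ and an index set $T$, let $A_T$ be $A$ with the entries outside $T\times T$ set to zero.

\begin{lemma}\label{lem:split}
If $A\succeq0$, then $A_T\preceq|T|\Diag(A_T)$ and $A\preceq2A_T+2A_{T^c}$.
\end{lemma}
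\begin{proof}
By linearity we may take $A=aa^\top$. Test against a vector $z$. The first claim is the Cauchy--Schwarz inequality $(\sum_{i\in T}z_ia_i)^2\le|T|\sum_{i\in T}z_i^2a_i^2$. The second is $(x+y)^2\le2x^2+2y^2$.
\end{proof}

In particular, if $s$ has at most $k$ non-zeros and $W\succeq0$, then
\begin{equation}\label{eq:sparse}
ss^\top\preceq k\Diag(ss^\top)\qquad\text{and}\qquad s^\top Ws\le k\,s^\top\Diag(W)s .
\end{equation}
Taking $W=P$ gives $\frob{PS^*}^2\le\rho\frob{S^*}^2$. Since $(I-P)S^*=(I-P)(M-N^*)$, for $\rho\le1/4$ we obtain
\begin{equation}\label{eq:apriori}
\frob{S^*}\le2\frob{M-N^*}.
\end{equation}

\begin{lemma}\label{lem:ht}
If $\infn{X-S}\le\zeta$, then $\Supp(HT_\zeta(X))\subseteq\Supp(S)$ and $\infn{HT_\zeta(X)-S}\le2\zeta$.
\end{lemma}
\begin{proof}
Where $S$ vanishes, $X$ is at most $\zeta$ in absolute value and is zeroed. Thresholding moves each entry by at most $\zeta$.
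\end{proof}

The next three lemmas carry out Steps I--III, under the assumptions of Theorem~\ref{thm:noise}.

\begin{lemma}\label{lem:feas}
There is a feasible point with $S=S^*$ and value at most $\frob{N^*}^2$.
\end{lemma}
\begin{proof}
Take $S=S^*$ and $\Sigma_j=s_js_j^\top$. Then \eqref{c1} holds by \eqref{eq:sparse}, and $Z=BB^\top$ with $B=\binom{S^*}{I}$. Take $G=B(I-Q)B^\top$, which satisfies \eqref{c2}. As $L^*(I-Q)=0$, the value is
\[
\frob{(S^*-M)(I-Q)}^2=\frob{N^*(I-Q)}^2\le\frob{N^*}^2 .
\]
For \eqref{c3}, let $x^\top$ be row $i$ of $S^*$, with support $T$. Put $W_i=2Q_{T^c}$ and $H=\alpha n\Diag(W_i)-W_i$. By Lemma~\ref{lem:split}, $Q\preceq2\alpha n\Diag(Q_T)+W_i$. Therefore
\[
Q+H\preceq2\alpha n\Diag(Q_T)+2\alpha n\Diag(Q_{T^c})=2\alpha n\Diag(Q)\preceq2\rho I\preceq\tfrac12I .
\]
Since $H$ is supported on $T^c\times T^c$, we have $Hx=0$. Hence
\[
(G-\tfrac12Z)[i]=\binom{x^\top}{I}(\tfrac12I-Q)\binom{x^\top}{I}^{\!\top}\succeq\binom{x^\top}{I}H\binom{x^\top}{I}^{\!\top}=\begin{pmatrix}0&0\\0&H\end{pmatrix}.\qedhere
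\]
\end{proof}

\begin{lemma}\label{lem:col}
At every feasible point, $\tr\Delta\ge\frob{S-S^*}^2$ and $\tr(P\Delta)\le2\rho\tr\Delta$.
\end{lemma}
\begin{proof}
Let $s_j^*$ be column $j$ of $S^*$. Expanding \eqref{eq:DF} gives $\Delta=\sum_j\Delta_j$, where
\[
\Delta_j=\Sigma_j-s_js_j^{*\top}-s_j^*s_j^\top+s_j^*s_j^{*\top}=(\Sigma_j-s_js_j^\top)+(s_j-s_j^*)(s_j-s_j^*)^\top .
\]
Both terms on the right are positive semidefinite, which proves the first claim.

Let $T$ be the support of $s_j^*$. Lemma~\ref{lem:split} gives $(\Delta_j)_T\preceq\alpha m\Diag((\Delta_j)_T)$. Off the support, $(\Delta_j)_{T^c}=(\Sigma_j)_{T^c}$. So restricting \eqref{c1} to $T^c$ gives $(\Delta_j)_{T^c}\preceq\alpha m\Diag((\Delta_j)_{T^c})$. By Lemma~\ref{lem:split} again,
\[
\Delta_j\preceq2(\Delta_j)_T+2(\Delta_j)_{T^c}\preceq2\alpha m\Diag(\Delta_j).
\]
Summing over $j$ and using (L2), we get $\tr(P\Delta)\le2\alpha m\sum_iP_{ii}\Delta_{ii}\le2\rho\tr\Delta$.
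\end{proof}

\begin{lemma}\label{lem:row}
At every feasible point, $\tr F\ge\frac12\tr\Delta$.
\end{lemma}
\begin{proof}
Let $x^\top$ be row $i$ of $S^*$. Row $i$ of $K_{S^*}$ is $(e_i^\top,-x^\top)$. By \eqref{c3} and \eqref{eq:sparse},
\[
F_{ii}-\tfrac12\Delta_{ii}=\binom1{-x}^{\!\top}(G-\tfrac12Z)[i]\binom1{-x}\ge x^\top(\alpha n\Diag(W_i)-W_i)x\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
The first assertion is Lemma~\ref{lem:feas}. Now take a feasible point of value at most $\frob{N^*}^2+\eta^2$. Since $F\preceq\Delta$, Lemmas~\ref{lem:col} and~\ref{lem:row} give
\[
\frob{(I-P)K_{S^*}G^{1/2}}^2=\tr F-\tr(PF)\ge(\tfrac12-2\rho)\tr\Delta\ge\tfrac{1-4\rho}2\frob{S-S^*}^2 .
\]
We have $K_{S^*}=K_M+(0\ \ L^*+N^*)$ and $(I-P)L^*=0$. Also, the lower right $n\times n$ block of $G$ is at most $I$ by \eqref{c2}. Thus
\[
\frob{(I-P)K_{S^*}G^{1/2}}\le\frob{K_MG^{1/2}}+\frob{(0\ \ N^*)G^{1/2}}\le(\frob{N^*}+\eta)+\frob{N^*}.
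\]
This proves the bound on $S$. The other bound follows from $M-S-L^*=S^*-S+N^*$ and $2\sqrt2+1<4$.
\end{proof}

It remains to solve the program. We use the ellipsoid method \cite[Theorem~2.4]{Bub15}. Suppose that a convex body in $\R^D$ has a separation oracle, lies in a given ball of radius $R_1$, and contains a ball of radius $R_0$. Let $f$ be linear, with $|f|\le B$ on the body. The method finds a point \emph{of the body} that minimizes $f$ to within $\epsilon$, using $O(D^2\log((R_1/R_0)(2+B/\epsilon)))$ oracle calls and $O(D^2)$ further operations per call.

\begin{lemma}\label{lem:solve}
Let $\alpha m\ge2$. Given $R\ge\frob M+\frob{N^*}$ and $\eta>0$, a feasible point of value at most $\frob{N^*}^2+\eta^2$ can be found in $\poly(n)\log(2+R/\eta)$ operations.
\end{lemma}
\begin{proof}
The feasible set is invariant under scaling $S$ by $c$, scaling each $\Sigma_j$ by $c^2$, and multiplying $G$ on both sides by $cI_m\oplus I_n$. So we may assume $R=1$. By \eqref{eq:apriori}, the point of Lemma~\ref{lem:feas} then has norm at most $\poly(n)$.

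At the point $S=0$, $\Sigma_j=I$, $G=\frac34Z$, $W_i=I/(8\alpha n)$, every linear matrix inequality has slack at least $I/(8n)$. The coefficients of the constraints are polynomially bounded. Hence the feasible set contains a ball of radius $1/\poly(n)$ around this point. Intersect the feasible set with a ball of radius $\poly(n)$ that contains both this ball and the point of Lemma~\ref{lem:feas}. Symmetric Gaussian elimination provides a separation oracle, and the ellipsoid method applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The objective is non-negative on the feasible set, so Theorem~\ref{thm:noise} with $N^*=0$ and $\eta=0$ gives the first assertion. With $\eta^2=\delta\zeta^2/2$, it gives $\frob{S-S^*}\le\zeta$ in Algorithm~\ref{alg:sdp}. Lemma~\ref{lem:ht} yields the claims on $\wh S$, and $\frob{\wh L-L^*}=\frob{\wh S-S^*}\le\epsilon$. The running time follows from Lemma~\ref{lem:solve}.
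\end{proof}

\section{Proof of Theorem~\ref{thm:fast}}\label{app:fast}

We use two Chernoff bounds, for $0<\gamma<1$. A sum of independent Bernoulli variables with mean at most $a$ exceeds $(1+\gamma)a$ with probability at most $e^{-\gamma^2a/3}$. If independent $p\times p$ matrices satisfy $0\preceq X_u\preceq RI$ and $\sum_u\mathbb EX_u=I$, then $\sum_uX_u\succeq(1-\gamma)I$ except with probability at most $pe^{-\gamma^2/(2R)}$ \cite{Tro12}. The \emph{leverage scores} of a subspace are the diagonal entries of its orthogonal projection.

Let $\bar\rho=(1-\delta)/4$ in part (a) and $\bar\rho=1/100$ in part (b). Put
\[
\gamma=\frac\delta4,\qquad k=\frac{(1+\gamma)\bar\rho\,d}\nu,\qquad\ell=\frac\nu{(1-\gamma)d},\qquad C=L^*_{\cI\cJ}.
\]
In part (a) we have $k\ell\le(1-\delta/2)/4$, because $(1-\delta)(1+\gamma)\le(1-\delta/2)(1-\gamma)$. In part (b) we have $k\ell=9/700<1/60$. The first lemma shows that the core inherits the assumptions.

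\begin{lemma}\label{lem:core}
With probability at least $1-1/(3n)$, the following hold.
\begin{enumerate}
\item Each row of $S^*_{:\cJ}$ and each column of $S^*_{\cI:}$ has at most $k$ non-zeros.
\item The row and column spaces of $C$ have leverage scores at most $\ell$.
\item There are $A,B$ with $\|A\|_2,\|B\|_2\le\sqrt n$ such that $L^*=ACB^\top$, $L^*_{:\cJ}=AC$ and $L^*_{\cI:}=CB^\top$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each count in the first claim has mean at most $\bar\rho d/\nu$, and $\bar\rho\ge1/100$. The claim follows from the scalar Chernoff bound and a union bound.

Let $L^*=U\Lambda V^\top$ be the compact SVD, and let $U_\cI,V_\cJ$ consist of the sampled rows of $U,V$. The matrix Chernoff bound with $R=\nu/d$ gives
\[
U_\cI^\top U_\cI\succeq(1-\gamma)\tfrac dmI,\qquad V_\cJ^\top V_\cJ\succeq(1-\gamma)\tfrac dnI .
\]
For large $c_0$, the total failure probability is at most $1/(3n)$. The column space of $C=U_\cI\Lambda V_\cJ^\top$ is the range of $U_\cI$. Its leverage scores have the form $u^\top(U_\cI^\top U_\cI)^{-1}u$ with $\|u\|_2^2\le\nu/m$, so they are at most $\ell$. The row space is treated in the same way. For the third claim, take $A=UU_\cI^\dagger$ and $B=VV_\cJ^\dagger$.
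\end{proof}

In part (a), line 4 therefore runs Algorithm~\ref{alg:sdp} with sparsity $k/d$, margin $\delta/2$ and accuracy $\eta$. In part (b) it uses the following routine.

\begin{lemma}[\textsc{Ridge}]\label{lem:ridge}
Let $X=C+E\in\R^{d\times d}$. Suppose that $E$ has at most $k$ non-zeros per row and column, that the row and column spaces of $C$ have leverage scores at most $\ell$, and that $k\ell\le1/60$. Start with $b=2\frob X$, and while $db>\eta$ repeat
\[
X\leftarrow X-HT_{3b/8}\Big(X\big(I+X^\top X/(3kb)^2\big)^{-1}\Big),\qquad b\leftarrow\tfrac34b .
\]
Each iteration takes $O(d^3)$ operations, and on termination $\frob{X-C}\le\eta$.
\end{lemma}
\begin{proof}
We show that $E=X-C$ always stays within its initial support and satisfies $\infn E\le b$. This holds initially by \eqref{eq:apriori}. Put $t=3kb$. By Lemma~\ref{lem:ht}, it suffices to prove
\begin{equation}\label{eq:ridge}
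\infn{X(I+X^\top X/t^2)^{-1}-E}\le\tfrac38b .
\end{equation}
Replace $X,C,E$ by their symmetric dilations, such as $\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$. The matrix in \eqref{eq:ridge} becomes a block of $f(X)-E$, where
\[
f(x)=\frac x{1+x^2/t^2}=\operatorname{Re}\frac{\mathrm it}{1+\mathrm ix/t}.
\]
Let $\Pi$ project onto the range of $C$, so that $\Pi_{uu}\le\ell$ for all $u$. Every row of $E$ has $\ell_1$ norm at most $t/3$, and so $\|E\|_2\le t/3$. Expanding $f$ in a power series gives
\[
\infn{f(E)-E}\le b\sum_{j\ge1}9^{-j}=b/8 .
\]
Let $R=(I+\mathrm iX/t)^{-1}$ and $R_0=(I+\mathrm iE/t)^{-1}$. Both have spectral norm at most $1$. Write $R_0-R=R_0HR_0$. The resolvent identity gives
\[
H=(\mathrm iC/t)RR_0^{-1}=R_0^{-1}R(\mathrm iC/t),
\]
so $H=\Pi H\Pi$. Also $\|H\|_2\le2\|R_0^{-1}\|_2^2\le20/9$. By the Neumann series, the rows and columns of $R_0$ have $\ell_1$ norm at most $3/2$. Hence the rows of $R_0\Pi$ and the columns of $\Pi R_0$ have $\ell_2$ norm at most $\frac32\sqrt\ell$. It follows that
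\[
\infn{f(X)-f(E)}\le t\infn{R_0\Pi H\Pi R_0}\le t\cdot\tfrac{20}9\cdot\tfrac94\ell=15k\ell b\le b/4 .
\]
Adding the two estimates proves \eqref{eq:ridge}.
\end{proof}

The next lemma solves the regression problems. It reads a number of coordinates that depends on the rank, but not on $\mu$.

\begin{lemma}[\textsc{Decode}]\label{lem:decode}
Let $V\in\R^{d\times p}$, with $1\le p\le n$, have orthonormal columns and rows $v_j^\top$. Let $D=XV^\top+S+E$ have at most $n$ rows, with $\infn E\le\xi$. Suppose that $\sum_{j\in\Supp(s)}\|v_j\|_2^2\le0.26$ for every row $s$ of $S$. There is a routine $\textsc{Decode}(D,V,\xi)$ that reads $q=\lceil c_0p\log n\rceil$ columns of $D$ and, with probability at least $1-1/(3n)$, returns $\wh X$ with
\[
\frob{\wh X-X}\le27n\sqrt{qd}\,\xi
\]
in $O(dq+nqp\log(2+\infn D/\xi))$ operations.
\end{lemma}
\begin{proof}
Draw $j_1,\dots,j_q$ independently, choosing $j$ with probability $\|v_j\|_2^2/p$. Put $\omega_u=\sqrt{p/q}/\|v_{j_u}\|_2$. For $z\in\R^d$ let $\wt z=(\omega_uz_{j_u})_{u\le q}$, and define $\wt V$ column by column in the same way. Each of the following events fails with probability at most $1/(9n)$.
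\begin{enumerate}
\item $\wt V^\top\wt V\succeq0.9I$. This is the matrix Chernoff bound with $R=p/q$.
\item For every row $s$ of $S$, the vector $\wt s$ has at most $0.3q/p$ non-zeros. The mean of this count is at most $0.26q/p$.
\item $\sum_u\omega_u^2\le9nd$. This is Markov's inequality, since the mean is at most $d$.
\end{enumerate}
Assume all three, and let $\Pi$ project onto the range of $\wt V$. The rows of $\wt V$ have squared norm $p/q$, so $\infn\Pi\le p/(0.9q)$. Consider one row $y=Vx+s+e$ of $D$. Then $\|\wt e\|_2\le\xi':=3\sqrt{nd}\,\xi$, and
\begin{equation}\label{eq:third}
\infn{\Pi w}\le\tfrac13\infn w\qquad\text{whenever }\Supp(w)\subseteq\Supp(\wt s).
\end{equation}
Start from $z_0=0$ and $b_0=\frac32(\|\wt y\|_2+\xi')$, and iterate
\[
z_{t+1}=HT_{b_t/3+\xi'}\big(\wt y-\Pi(\wt y-z_t)\big),\qquad b_{t+1}=\tfrac23b_t+2\xi' .
\]
We claim that $\Supp(z_t)\subseteq\Supp(\wt s)$ and $\infn{z_t-\wt s}\le b_t$. For $t=0$ this follows from \eqref{eq:third} and $\wt s-\Pi\wt s=(I-\Pi)(\wt y-\wt e)$. For the inductive step, note that
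\[
\wt y-\Pi(\wt y-z_t)=\wt s+\Pi(z_t-\wt s)+(I-\Pi)\wt e,
\]
and apply \eqref{eq:third} and Lemma~\ref{lem:ht}.

Since $b_0\le\frac32\xi'(1+\infn D/\xi)$, we reach $b_t\le7\xi'$ after $O(\log(2+\infn D/\xi))$ iterations. Each costs $O(qp)$, once an orthonormal basis of the range of $\wt V$ has been computed. Return $\wh x=\wt V^\dagger(\wt y-z_t)$. Its error is at most $0.9^{-1/2}(7\sqrt q+1)\xi'\le9\sqrt q\,\xi'$. Summing the squared errors over the rows proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Condition on the event of Lemma~\ref{lem:core}. By Theorem~\ref{thm:main} or Lemma~\ref{lem:ridge}, line 4 succeeds in $O(d^{O(1)}\vartheta)$ or $O(d^3\vartheta)$ operations, respectively. Write $H=C-\wh C$, so that $\|H\|_2\le\eta\le\tau/100$. By Weyl's inequality, $\wh\Lambda$ has size $p\le r$. Moreover $\|C-\wh U\wh\Lambda\wh V^\top\|_2\le\tau+\eta$. If $p=0$, then $\frob{L^*}\le2n^{3/2}\tau\le\epsilon$, so assume $p\ge1$.

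We check the assumptions of Lemma~\ref{lem:decode}. We have $\wh V=(C-H)^\top\wh U\wh\Lambda^{-1}$. So the component of $\wh V$ orthogonal to the row space of $C$ has spectral norm at most $\eta/\tau\le\sqrt\ell/100$. The rows of $\wh V$ therefore have norm at most $1.01\sqrt\ell$, and any $k$ of them have total squared norm at most $1.01^2k\ell<0.26$. With $X=AC\wh V$,
\[
M_{:\cJ}=X\wh V^\top+S^*_{:\cJ}+AC(I-\wh V\wh V^\top),
\]
and the last term has spectral norm at most $2\sqrt n\,\tau$. The same argument applies to $(M_{\cI:})^\top$, with $Y=BC^\top\wh U$. Hence, with total failure probability at most $1/n$,
\[
\frob{\wh X-X},\ \frob{\wh Y-Y}\le\Gamma\tau,\qquad\Gamma:=54n^{3/2}\sqrt{qd}\le(nd)^{O(1)} .
\]
It remains to assemble the factors. We have $C\wh V=\wh U\wh\Lambda+H\wh V$ and $\wh U^\top C=\wh\Lambda\wh V^\top+\wh U^\top H$. These identities give $\|X\wh\Lambda^{-1}\|_2,\|Y\wh\Lambda^{-1}\|_2\le2\sqrt n$, and
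\[
\|C\wh V\wh\Lambda^{-1}\wh U^\top C-C\|_2\le(\tau+\eta)+2\eta+\eta^2/\tau\le2\tau .
\]
Multiplying by $A$ and $B^\top$ yields $\frob{X\wh\Lambda^{-1}Y^\top-L^*}\le2n^{3/2}\tau$. Using also $\|\wh\Lambda^{-1}\|_2\le1/\tau$, we conclude that
\[
\frob{\wh X\wh\Lambda^{-1}\wh Y^\top-L^*}\le(2n^{3/2}+4\sqrt n\,\Gamma+\Gamma^2)\tau\le\epsilon
\]
when $c_1$ is large enough. The algorithm reads at most $d^2+(m+n)q$ entries, with $q=O(r\log n)$. The operation count is the sum of the costs of line 4, one SVD of order $d$, and two calls to \textsc{Decode}.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

\textbf{Part (a).} Let $u\in\{\pm1\}^{2h}$ have $h$ entries of each sign. Put $A_1=\one\one^\top$ and $A_2=uu^\top$. The difference $A_1-A_2$ is twice a sum of $h$ permutation matrices with disjoint supports. Split it as $D_1+D_2+D_3$, using $g$, $g$ and $h-2g$ of these permutations. Then
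\[
A_1-D_1-\tfrac12D_3=A_2+D_2+\tfrac12D_3 .
\]
In each matrix, replace every entry by a constant block of size $\frac m{2h\nu}\times\frac n{2h\nu}$. Place $r$ copies of the result along the diagonal and pad with zeros, which is possible since $r\le\nu$. Let $L_1,L_2,S_1,S_2,N_1,N_2$ be the matrices obtained from $A_1,A_2,-D_1,D_2,-\frac12D_3,\frac12D_3$.

The matrices $L_1,L_2$ have rank $r$, and their non-zero leverage scores are $\nu/m$ and $\nu/n$. Each row and column of $S_1,S_2$ has at most a fraction $g/(2h\nu)=\alpha$ of non-zeros. Finally, $\frob{D_3}^2=(1-2g/h)\frob{A_1-A_2}^2$ and $1-2g/h=1-4\rho$. \qed

\textbf{Part (b).} Let $L^*=\one\one^\top$ and $\Pi=I-\one\one^\top/n$. Suppose that $S^*$ agrees with a matrix $H$ on $\Supp(S^*)$. The one-sided derivative of \eqref{eq:pcp} at $L^*$ in the direction $H$ is then
\[
\tfrac1n\one^\top H\one+\|\Pi H\Pi\|_*+\lambda(\|H\|_1-2\|S^*\|_1).
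\]
First take $S^*=H=-\one_T\one_T^\top$ with $|T|=2n/9$. The derivative is
\[
-\tfrac{4n}{81}+\tfrac{14n}{81}-\tfrac{4\lambda n^2}{81}=\tfrac n{81}(10-4\lambda n),
\]
which is negative if $\lambda n>5/2$.

Next take $H=\one_T\one^\top+\one\one_T^\top-\one\one^\top$ with $|T|=n/3$. This matrix equals $1$ on $T\times T$, equals $-1$ on $T^c\times T^c$, and vanishes elsewhere. Also $\Pi H\Pi=0$. Let $S^*$ be the restriction of $H$ to a circulant pattern in each of these two blocks, with $2n/9$ entries per row and column. The derivative is
\[
-\tfrac n3+\lambda n^2\left(\tfrac59-\tfrac49\right)=\tfrac n9(\lambda n-3),
\]
which is negative if $\lambda n<3$. Every $\lambda$ falls in at least one of the two cases. \qed

\textbf{Part (c).} Divide the rows, and also the columns, into $r$ groups whose sizes differ by at most one. Let $A\in\{0,1\}^{m\times r}$ and $B\in\{0,1\}^{r\times n}$ be the indicator matrices of the groups. The column space of $A$ and the row space of $B$ have leverage scores at most $2r/m$ and $2r/n$. Take $L^*=cA(B+\theta\Xi)$, where $\Xi$ is a uniformly random $r\times n$ sign matrix. For small $\theta>0$, continuity gives (L2) with $\mu=2$ for every $\Xi$. Choose $c$ with $c\theta>\epsilon$. A correct output then determines $\Xi$, while each entry of $L^*$ reveals only one sign. With fewer than $nr$ reads, the success probability is at most $1/2$.

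For the second bound, divide the matrix into $\nu^2$ equal blocks of size $\frac m\nu\times\frac n\nu$. Let $L^*$ equal $\pm3\epsilon$, with one random sign, on one uniformly random block, and zero elsewhere. This satisfies (L1) and (L2). An algorithm making $t$ reads sees a non-zero entry with probability at most $t/\nu^2$. The output it gives after seeing only zeros is correct for at most one of the $2\nu^2$ candidates. Thus $2/3\le t/\nu^2+1/(2\nu^2)$, and $t\ge\nu^2/6$. \qed

\end{document}
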